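\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{thmtools}
\usepackage{thm-restate}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title[Linearly Bounded Combings and Conjugacy]{Groups with linearly bounded
combings can have undecidable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{conjugacy problem, combable group, quadratic Dehn function,
Bestvina--Brady group}
\subjclass[2020]{20F10, 20F65, 20F67}

\begin{document}

\begin{abstract}
We construct a group with undecidable conjugacy problem that has a finite
classifying space and a synchronous combing by paths of linearly bounded length.
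In particular, it is torsion-free, its Dehn function is quadratic and its
asymptotic cones are contractible. The main step is to realize a complex built
from Bestvina--Brady level sets as a Lipschitz retract of a $\CAT(0)$ space, in
such a way that symmetries of order six record the orbits of a prescribed
function of Collatz type.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Several weak forms of nonpositive curvature have been proposed in order to
isolate what hyperbolic groups, $\CAT(0)$ groups and their relatives have in
common. One of these is Hoda's strong shortcut property \cite{Hod18,Hod20},
which Hoda and Krishna M~S showed is inherited by a relatively hyperbolic group
from its parabolic subgroups \cite{HK20}. Conditions of this kind control how
loops are filled, and so they solve the word problem. In the classical examples
the conjugacy problem is decidable too, but the proofs use a system of preferred
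paths that is invariant under the group. We show that invariance cannot be
dropped, even when the paths contract the group as efficiently as geodesics
contract a $\CAT(0)$ space.

\begin{defn}[Linearly bounded combing]
Let $G$ be a finitely generated group with a word metric $d$. A \emph{linearly
bounded combing} of $G$ is a family of maps
$\sigma_g\colon\{0,1,2,\dots\}\to G$, for $g\in G$, such that for some $C$ and
all $g,g',t$,
\begin{enumerate}
\item $\sigma_g(0)=1$ and $d(\sigma_g(t),\sigma_g(t+1))\le C$,
\item $\sigma_g(t)=g$ whenever $t\ge C\,d(1,g)$, and
\item $d(\sigma_g(t),\sigma_{g'}(t))\le C\,d(g,g')$.
\end{enumerate}
It is a \emph{bicombing} if also
$d(g'\sigma_g(t),\sigma_{g'g}(t))\le C\,d(1,g')$.
\end{defn}

Automatic groups have linearly bounded combings \cite{ECH92}. Biautomatic groups
and $\CAT(0)$ groups have linearly bounded bicombings, and a group with a
bicombing has decidable conjugacy problem by a theorem of Short \cite{Sho90}.
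We prove the following.

\begin{restatable}{thrm}{main}\label{main}
There is a group $G$ such that
\begin{enumerate}
\item $G$ has a finite classifying space of dimension $5$,
\item $G$ has a linearly bounded combing, and
\item the conjugacy problem for $G$ is undecidable.
\end{enumerate}
Moreover, a subgroup of index six in $G$ has a linearly bounded bicombing.
\end{restatable}

There are two close precedents. Bridson constructed combable groups with
undecidable conjugacy problem \cite{Bri03}. His combing paths have quadratically
bounded length, which gives a cubic bound on the Dehn function. Olshanskii and
Sapir used $S$-machines to construct a group with quadratic Dehn function and
undecidable conjugacy problem, answering a question of Rips \cite{OS20}. As far
as we know, their construction gives neither a combing nor a finite classifying
space. A linearly bounded combing yields a quadratic isoperimetric inequality,
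so Theorem~\ref{main} contains both of these existence results. It also shows
that the failure of decidable conjugacy to pass to finite extensions, discovered
by Collins and Miller \cite{CM77}, occurs for bicombable groups.

The group $G$ comes from a general construction. Let $k$ be a positive odd
integer and let $J=\{1,3,\dots,2k-1\}$. For each $j\in J$ let $m_j$ be a
positive odd integer such that $k$ divides $jm_j$. We call the self-map
\begin{equation}\label{eq:conway}
f(n)=\frac{m_j}{k}\,n\qquad\text{for } n\equiv j \pmod{2k}
\end{equation}
of the odd integers a \emph{Conway function}, after \cite{Con72}. Its
\emph{grand orbits} are the classes of the equivalence relation generated by
$n\sim f(n)$. Throughout, $Q=\langle q\rangle$ is a cyclic group of order six.

\begin{restatable}{thrm}{realize}\label{realize}
For every Conway function $f$ there are a group $\Gamma=H\rtimes Q$, a piecewise
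Euclidean complex $Y$ of dimension $4$ and a complete $\CAT(0)$ space $W$, with
isometric actions of $\Gamma$ on $Y$ and $W$, such that
\begin{enumerate}
\item $H$ acts freely, properly and cocompactly on $Y$,
\item there are $H$-equivariant Lipschitz maps $I\colon Y\to W$ and
$R\colon W\to Y$ with $R\circ I=\mathrm{id}_Y$, and
\item the conjugacy classes of $\Gamma$ that consist of finite order elements of
the coset $Hq$ are in bijection with the grand orbits of $f$, and a word in the
class corresponding to $n$ can be computed from $n$.
\end{enumerate}
\end{restatable}

Our group $G$ acts geometrically on $Y\times\R$, which is a Lipschitz retract of
a $\CAT(0)$ space. Its asymptotic cones are therefore contractible. By Wenger's
theorem \cite{Wen05}, the space $Y\times\R$ also satisfies Euclidean
isoperimetric inequalities for integral currents in all dimensions. Thus none of
these filling properties implies that the conjugacy problem is decidable. We do
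not claim that the combing paths are quasi-geodesics, and we do not know whether
$G$ is automatic or strongly shortcut. In particular, we do not settle the
conjugacy problem for automatic groups \cite[Question~2.5.8]{ECH92}; see
\cite{BRS26} for a recent account.

The proof starts from an observation of Leary and Nucinkis \cite{LN03}: in
suitable finite extensions of the groups of Bestvina and Brady \cite{BB97},
certain finite subgroups are classified up to conjugacy by an integer height.
Leary \cite{Lea05} extended this to all finite groups not of prime power order,
using fixed point free actions on contractible complexes of the kind introduced
by Conner and Floyd \cite{CF59}. We attach weights to the Conner--Floyd
telescope so that moving one step along it applies $f$ to the height. The main
new work is geometric. We thicken each level set to a $\CAT(0)$ space by gluing
Euclidean spaces at right angles, and we use a contraction of the telescope to
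retract the thickening back. The contraction cannot commute with $Q$, and this
is where invariance of the combing is lost.

\subsection*{Structure of the paper}
Section~\ref{sec:level} introduces weighted level sets and
Section~\ref{sec:chambers} constructs their $\CAT(0)$ thickenings. In
Section~\ref{sec:telescope} we recall the Conner--Floyd telescope and give a
formula for the retraction. In Section~\ref{sec:graph} we assemble $\Gamma$, $Y$
and $W$. Section~\ref{sec:proof} classifies the relevant elements of order six
and completes the proofs of Theorems~\ref{main} and~\ref{realize}.

\section{Level sets \`a la Bestvina and Brady}\label{sec:level}

Let $K$ be a finite simplicial complex. A \emph{face} of $K$ is a nonempty
simplex, regarded as a set of vertices, and $V=V(K)$ is the set of faces. Two
faces are \emph{comparable} if one contains the other, and a \emph{chain} is a
set of pairwise comparable faces. Let $\St(v)$ be the set of faces comparable
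with $v$, including $v$ itself.

We write $(e_v)_v$ for the standard basis of $\R^V$, and $\Sigma u$ for the sum
of the coordinates of $u\in\R^V$. We call $u$ a \emph{chain vector} if $\supp u$
is a chain.

\begin{defn}
Let $A(K)$ be the right-angled Artin group with generating set $V$ in which
comparable faces commute. Let $X(K)$ be the universal cover of its Salvetti
complex. This is a $\CAT(0)$ cube complex with vertex set $A(K)$ and an edge
labelled $v$ from $x$ to $xv$. The labels of any cube form a chain.
\end{defn}

\begin{defn}
A \emph{scale} on $K$ is a function $\nu\colon A(K)\to 2\Z+1$ such that
$\nu(xv)=\nu(x)-\omega_v$ for all $x$ and $v$, where the \emph{weights}
$\omega_v$ are positive even integers. We write $N(K,\nu)$ for the kernel of the
homomorphism $A(K)\to\Z$ given by $v\mapsto\omega_v$.
\end{defn}

Fix a scale. For $x\in A(K)$ and a chain $\sigma$, the coset
$x\langle\sigma\rangle$ spans a flat in $X(K)$. We identify this flat with
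$\R^\sigma$ so that $x\prod v^{n_v}$ has coordinates $\sum n_v\omega_ve_v$. In
this way $x$ and a chain vector $u$ determine a point $[x,u]$ of $X(K)$, and
\begin{equation}\label{eq:shift}
[x,u]=[xv,\,u-\omega_ve_v]\qquad\text{if }\supp u\subset\St(v).
\end{equation}
These relations generate all coincidences between such points. Indeed, they
bring any pair $(x,u)$ to a form with $0\le u_v<\omega_v$ for all $v$, and this
form is determined by the point.

\begin{defn}
The \emph{level set} is
$Y(K,\nu)=\{[x,u] : \Sigma u=\nu(x)\}\subset X(K)$. Its \emph{cells} are its
nonempty intersections with cubes. We metrize them using the Euclidean norm
\begin{equation}\label{eq:norm}
\|u\|^2=\sum_{p\in V}\omega_p^{-2}\Bigl(\sum_{v\supset p}u_v\Bigr)^2
\end{equation}
on $\R^V$.
\end{defn}

The form \eqref{eq:norm} is positive definite because the inner sums are a
unitriangular change of coordinates. It makes each chain span an orthoscheme, as
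in the work of Brady and McCammond \cite{BM10}.

\begin{rmk}\label{rmk:cocompact}
The weights are even and $\nu$ is odd, so $Y(K,\nu)$ contains no vertex of
$X(K)$. Each cell is therefore a hyperplane section of a unique cube, and that
cube has a nonempty set of labels. In particular, $\dim Y(K,\nu)=\dim K$ whenever
$\nu$ takes every odd value. A cube with initial vertex $x$ meets $Y(K,\nu)$
only if $0<\nu(x)<\sum_v\omega_v$. Hence $N(K,\nu)$ acts freely on the set of
cells, with finitely many orbits.
\end{rmk}

If $Q$ acts on $K$ then $A(K)\rtimes Q$ acts on $X(K)$. The next lemma is the
observation of Leary and Nucinkis \cite{LN03}.

\begin{lem}\label{lem:fixed}
Suppose that $q$ preserves no face of $K$. Then each finite order element of the
coset $A(K)q$ fixes exactly one vertex of $X(K)$.
\end{lem}

\begin{proof}
The fixed set of such an element is nonempty and convex, since $X(K)$ is a
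complete $\CAT(0)$ space. If it met the interior of a cube of positive dimension
then $q$ would preserve the chain of labels of that cube, and hence the largest
face in the chain. So the fixed set consists of vertices, and it is a single
vertex because it is connected.
\end{proof}

\section{Chambers and a $\CAT(0)$ thickening}\label{sec:chambers}

In this section we map $Y(K,\nu)$ to a $\CAT(0)$ space. The space is obtained by
dropping the requirement that $u$ be a chain vector, while keeping the
relations \eqref{eq:shift}.

\begin{defn}
The \emph{chamber} at $x\in A(K)$ and its \emph{walls} are the affine spaces
\[
\Omega_x=\{u\in\R^V:\Sigma u=\nu(x)\},\qquad
E_{x,v}=\{u\in\Omega_x:\supp u\subset\St(v)\},
\]
with the metric given by \eqref{eq:norm}. We write $(x,u)$ for a point of
$\Omega_x$. The translation $\tau_v(u)=u-\omega_ve_v$ is an isometry
$E_{x,v}\to E_{xv,v}$.

For $D\subset A(K)$, let $W(D)$ be the union of the chambers $\Omega_x$ with
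$x\in D$, glued by $\tau_v$ whenever $x,xv\in D$. The distance between two
points is the infimum of the lengths of paths made of finitely many segments in
chambers. The \emph{thickening} $W(K,\nu)$ is the completion of $W(A(K))$.
\end{defn}

By \eqref{eq:shift}, the formula $I[x,u]=(x,u)$ defines a map
$I\colon Y(K,\nu)\to W(K,\nu)$. It is $1$-Lipschitz on each cell.

Let $K_0\subset K$ be a nonempty full subcomplex and let $x_0\in A(K)$. Then
$\nu_0(y)=\nu(x_0y)$ is a scale on $K_0$, and the associated norm on
$\R^{V(K_0)}$ is the restriction of \eqref{eq:norm}. We will prove the
following.

\begin{thrm}\label{thm:cat0}
The space $W(K,\nu)$ is $\CAT(0)$. For $K_0$ and $x_0$ as above, the map
$(y,u)\mapsto(x_0y,u)$ extends to an isometric embedding
$W(K_0,\nu_0)\to W(K,\nu)$.
\end{thrm}

We need the gluing theorem and one lemma of linear algebra.

\begin{thrm}[{Reshetnyak, see \cite[Theorem~II.11.1]{BH99}}]\label{thm:glue}
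If two complete $\CAT(0)$ spaces are glued along isometric nonempty closed
convex subspaces then the result is a complete $\CAT(0)$ space, and both spaces
embed in it isometrically.
\end{thrm}

\begin{lem}\label{lem:orth}
Let $x\in A(K)$.
\begin{enumerate}
\item If $v$ and $w$ are comparable then the orthogonal projection
$\Omega_x\to E_{x,v}$ maps $E_{x,w}$ into $E_{x,v}\cap E_{x,w}$.
\item Let $K_0$ be a full subcomplex, let $v\in V(K_0)$ and let $P$ be the
orthogonal projection $\R^V\to\R^{V(K_0)}$. Then $P(E_{x,v})\subset E_{x,v}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:norm}, there is an orthonormal basis $(\epsilon_p)_{p\in V}$ with
$e_v=\sum_{p\subset v}\omega_p^{-1}\epsilon_p$. For a set $U$ of vertices of
$K$, let $P_U$ be the orthogonal projection onto the span of the $\epsilon_p$
with $p\subset U$. Then $P_Ue_p=e_{p\cap U}$, where $e_\emptyset=0$. If
$v\subset U$ and $p\in\St(v)$ then $p\cap U\in\St(v)$. So in this case $P_U$
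maps $\R^{\St(v)}$ to itself and preserves $\Sigma$ on it. Taking $U$ to be the
vertex set of $K_0$ proves (2).

For (1), let $L_v=\{u\in\R^{\St(v)}:\Sigma u=0\}$. The two walls share the point
$\nu(x)e_v$, so it suffices to show that the orthogonal projections onto $L_v$
and $L_w$ commute. We may assume that $v\subset w$. Then $P=P_w$ maps each of
$L_v$ and $L_w$ into itself, so both split along the orthogonal decomposition
$\operatorname{im}P\oplus\ker P$. The space $PL_w$ consists of all vectors of
sum zero supported on faces of $w$, so $PL_v\subset PL_w$. The space $(1-P)L_w$
is spanned by the vectors $e_p-e_w$ with $p\supset w$. These lie in
$L_v\cap\ker P$, so $(1-P)L_w\subset(1-P)L_v$. In each summand the two subspaces
are thus nested, and the projections commute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cat0}]
Call $D\subset A(K)$ \emph{convex} if it is the vertex set of a nonempty convex
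subcomplex of $X(K)$. We show by induction on $|D|$ that if $D_0\subset D$ are
finite convex sets then $W(D)$ is complete and $\CAT(0)$, and $W(D_0)\to W(D)$ is
an isometric embedding. This is clear if $|D|=1$, and otherwise it is enough to
treat the case $D_0\ne D$.

Choose a minimal halfspace $D_+$ of $D$ disjoint from $D_0$, and let
$D'=D\setminus D_+$. Every vertex of $D_+$ is adjacent to $D'$, since otherwise a
second hyperplane would separate it from $D'$ and would bound a smaller
halfspace. So $D_+=D_-v^{\pm1}$ for a convex set $D_-\subset D'$ and a face $v$.
Every edge of $D_-$ or $D_+$ has a label $w\neq v$ comparable with $v$.

Let $Z_\pm\subset W(D_\pm)$ be the union of the walls $E_{x,v}$ with
$x\in D_\pm$. Project each chamber of $W(D_\pm)$ orthogonally onto $E_{x,v}$. If
$x,xw\in D_\pm$ then, by Lemma~\ref{lem:orth}(1), the projection restricts on
$E_{x,w}$ to the orthogonal projection onto $E_{x,v}\cap E_{x,w}$. The isometry
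$\tau_w$ carries this intersection onto $E_{xw,v}\cap E_{xw,w}$. The projections
therefore agree under the gluings, and they define a $1$-Lipschitz retraction
$W(D_\pm)\to Z_\pm$.

By induction $W(D_\pm)$ is $\CAT(0)$, so the retraction shows that $Z_\pm$ is
closed and convex. It also shows that distances in $Z_\pm$ can be computed using
paths in the walls $E_{x,v}$. Since translations commute, $\tau_v^{\pm1}$ matches
such paths in $Z_-$ with such paths in $Z_+$, so it is an isometry $Z_-\to Z_+$.
By induction again, $W(D_-)$ embeds isometrically in the $\CAT(0)$ space
$W(D')$. The space $W(D)$ is obtained by gluing $W(D')$ to $W(D_+)$ along
$Z_-\cong Z_+$, and $D_0\subset D'$. Theorem~\ref{thm:glue} completes the
induction.

Every finite subset of $A(K)$ lies in a finite convex set. So $W(A(K))$ is a
directed union of isometrically embedded $\CAT(0)$ spaces, and its completion is
$\CAT(0)$.

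For the second statement, note that the coset $x_0A(K_0)$ is convex. Let $D$ be a
finite convex subset of it. Project each chamber $\Omega_x$ of $W(D)$
orthogonally onto $\Omega_x\cap\R^{V(K_0)}$. By Lemma~\ref{lem:orth}(2), on a
wall $E_{x,v}$ with $v\in V(K_0)$ this projection equals $P$, which commutes with
$\tau_v$. We obtain a $1$-Lipschitz left inverse to the $1$-Lipschitz map from
the corresponding part of $W(K_0,\nu_0)$ to $W(D)$. That map is thus isometric,
and the statement follows by exhausting the coset and completing.
\end{proof}

\section{A telescope and a Lipschitz retraction}\label{sec:telescope}

The goal of this section is Proposition~\ref{prop:r}, which pushes a chamber
into the set of chain vectors while respecting the walls. We first recall the
construction of Conner and Floyd \cite{CF59}; see also
\cite[Section~I.8]{Bre72}.

\begin{lem}\label{lem:cf}
There is a finite $4$-dimensional simplicial complex $M$ with an action of $Q$
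such that $q$ preserves no face and the following holds. There are disjoint full
$Q$-invariant subcomplexes $S^-,S^+\subset M$, both equivariantly isomorphic to a
triangulated $3$-sphere $S$, such that $S^+\hookrightarrow M$ is a homotopy
equivalence and $S^-\hookrightarrow M$ is null-homotopic.
\end{lem}

\begin{proof}
Let $q$ act on $S^3\subset\mathbb{C}^2$ by
$(z_1,z_2)\mapsto(-z_1,e^{2\pi i/3}z_2)$. It has no fixed point. The map
$(r_1e^{i\theta_1},r_2e^{i\theta_2})\mapsto(r_1e^{3i\theta_1},r_2e^{-2i\theta_2})$
is equivariant and has degree $-6$. Choose a ball whose six translates are
disjoint. Alter the map inside this ball so as to raise the degree by one, and
repeat the alteration equivariantly. As $Q$ preserves orientation, we obtain an
equivariant map of degree zero.

By equivariant simplicial approximation, there are an invariant triangulation
$S_0$ of $S^3$, an invariant subdivision $S_1$ and equivariant simplicial maps
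$\phi_-,\phi_+\colon S_1\to S_0$ of degrees one and zero respectively. Form the
poset $V(S_0)_-\sqcup V(S_1)\sqcup V(S_0)_+$ in which each part is ordered by
inclusion, and $p\in V(S_0)_\pm$ lies below $p'\in V(S_1)$ if
$p\subset\phi_\pm(p')$. Its order complex $M$ is a simplicial double mapping
cylinder of $\phi_-$ and $\phi_+$. Let $S^\pm$ be the order complex of
$V(S_0)_\pm$. The degrees of $\phi_\pm$ give the homotopical statements. No
element of the poset is fixed by $q$, so no chain in it is preserved by $q$.
\end{proof}

From now on $V=V(M)$, and $\St(v)$ is taken in $M$. The \emph{telescope} is the
complex $T=M_0\cup M_1\cup\cdots$ obtained from copies of $M$ by identifying
$S^+\subset M_e$ with $S^-\subset M_{e+1}$. We identify $M$ with $M_0$ and let
$\iota\colon T\to T$ be the shift taking $M_e$ to $M_{e+1}$. Each union
$M_0\cup\dots\cup M_e$ deformation retracts to its last sphere, which is
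null-homotopic in $M_{e+1}$. Hence $T$ is contractible.

By barycentric subdivision, we identify $T$ with the set of nonnegative chain
vectors of sum one in $\R^{V(T)}$. For $F\subset V$, let $\Delta(F)$ be the
simplex of all nonnegative vectors of sum one supported in $F$.

\begin{lem}\label{lem:rho}
There is a piecewise linear map $\rho\colon\Delta(V)\to T$ such that
$\supp\rho(z)\subset\St(v)$ whenever $\supp z\subset\St(v)$, and such that
$\rho\circ\iota=\iota\circ\rho$ on $\Delta(V(S^-))$.
\end{lem}

\begin{proof}
Call a nonempty set $F\subset V$ \emph{starred} if it lies in some $\St(v)$. For
such $F$, let $\Lambda(F)$ be the set of faces of $M$ that can be formed from
members of $F$ by unions and intersections. Let $C(F)\subset T$ consist of the
points supported in $\Lambda(F)$. If $F$ is not starred, put $C(F)=T$. Then
$C(F')\subset C(F)$ whenever $F'\subset F$.

The sets comparable with a given set are closed under unions and intersections.
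So $F\subset\St(v)$ implies $\Lambda(F)\subset\St(v)$. In that case let $a$ be
the intersection of the members of $F$ that contain $v$ or, if there are none,
the union of all members of $F$. Then $a\in\Lambda(F)$ and $F\subset\St(a)$, so
$C(F)$ is a cone with apex $a$. Thus every $C(F)$ is contractible.

If $F\subset V(S^\pm)$ is starred then $\Lambda(F)\subset V(S^\pm)$ by fullness,
and in particular $a\in V(S^\pm)$. So a set $F\subset V(S^-)$ is starred if and
only if $\iota F$ is starred, and in either case $\iota C(F)\subset C(\iota F)$.

We now define $\rho$ so that $\rho(\Delta(F))\subset C(F)$ for all $F$. First do
this for $F\subset V(S^-)$, by induction on $|F|$, using contractibility to
extend over each simplex. Next define $\rho$ on $\Delta(V(S^+))$ by
$\rho\circ\iota=\iota\circ\rho$. Finally, extend over the remaining simplices by
induction on $|F|$.
\end{proof}

By compactness, the image of $\rho$ lies in $M_0\cup\dots\cup M_d$ for some $d$.

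\begin{prop}\label{prop:r}
There is a Lipschitz map $r\colon\R^V\to\R^{V(M_0\cup\dots\cup M_d)}$ such that
\begin{enumerate}
\item $r(u)$ is a chain vector, $\Sigma r(u)=\Sigma u$ and $r(tu)=t\,r(u)$ for
$t>0$,
\item $r(u)=u$ if $u$ is a chain vector,
\item if $\supp u\subset\St(v)$ then $\supp r(u)\subset\St(v)$ and
$r(u+te_v)=r(u)+te_v$ for all $t\in\R$, and
\item $r(\iota u)=\iota r(u)$ if $\supp u\subset V(S^-)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u\in\R^V$. For $p\in V$, let $\alpha_p$ be the maximum of $|u_{p'}|$ over
$p'\notin\St(p)$. Let $b_p$ be the point of the interval
$[-2\alpha_p,2\alpha_p]$ nearest to $u_p$, and let
\[
z_p=\max\bigl(0,\ |b_p|-\tfrac12\|b\|_\infty\bigr).
\]
Then $\supp z\subset\supp b\subset\supp u$, and $z=0$ only if $b=0$. Put
\[
r(u)=(u-b)+(\Sigma b)\,\rho\Bigl(\frac{z}{\Sigma z}\Bigr),
\]
where the second term is zero if $b=0$.

The vectors $b$ and $z$ are Lipschitz functions of $u$, and
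$|\Sigma b|\le 2|V|\,\Sigma z$. For nonzero nonnegative vectors $z$ and $z'$ we
have
\[
\Bigl\|\frac{z}{\Sigma z}-\frac{z'}{\Sigma z'}\Bigr\|_1
\le\frac{2\|z-z'\|_1}{\Sigma z}.
\]
Since $\rho$ is bounded and Lipschitz, it follows that $r$ is Lipschitz.

We have $p\in\supp(u-b)$ exactly when $|u_p|>2\alpha_p$. This cannot hold for
two incomparable faces, so $u-b$ is a chain vector. If it holds for $p$ then
$|b_p|=2\alpha_p$, and every $p'\notin\St(p)$ satisfies
$|b_{p'}|\le\alpha_p\le\frac12\|b\|_\infty$. Hence $\supp z\subset\St(p)$, and by
Lemma~\ref{lem:rho} the second term of $r(u)$ is supported in $\St(p)$. That
term is itself a chain vector, so $r(u)$ is a chain vector. The rest of (1) is
immediate from the formula.

If $u$ is a chain vector then $\alpha_p=0$ for $p\in\supp u$. So $b=0$, which
proves (2).

Suppose that $\supp u\subset\St(v)$. Then $\supp r(u)\subset\St(v)$ by
Lemma~\ref{lem:rho}. We claim that replacing $u$ by $u+te_v$ does not change $b$.
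If $p\notin\St(v)$ then $u_p=0$, so $b_p=0$. If $p=v$ then $\alpha_p=0$, so again
$b_p=0$. For the remaining $p$, neither $u_p$ nor $\alpha_p$ depends on $u_v$.
This proves the claim, and (3) follows.

Finally, $b$ and $z$ depend only on the nonzero coordinates of $u$ and on which
faces in $\supp u$ are comparable. So (4) follows from Lemma~\ref{lem:rho}.
\end{proof}

\section{A graph of groups that iterates a Conway function}\label{sec:graph}

Fix a Conway function $f$, with notation as in \eqref{eq:conway}. In this
section we construct $\Gamma$, $Y$ and $W$, and we prove parts (1) and (2) of
Theorem~\ref{realize}.

Let $A=A(M)$ and $A^\pm=A(S^\pm)$. If $y$ is an element of $A(S)\rtimes Q$ or of
$\R^{V(S)}$, we write $y^\pm$ for its copy over $S^\pm$. For $j\in J$, let
$\nu_j$ be the scale on $M$ with $\nu_j(1)=f(j)$ and with weights
\[
\omega_v=
\begin{cases}
2m_j & \text{if } v\in V(S^-),\\
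2k & \text{if } v\in V(S^+),\\
2 & \text{otherwise.}
\end{cases}
\]
The third case occurs because $M$ is connected, so $\nu_j$ takes every odd value.
Write $N_j$, $Y_j$ and $W_j$ for $N(M,\nu_j)$, $Y(M,\nu_j)$ and $W(M,\nu_j)$. The
weights are $Q$-invariant, so $\Gamma_j=N_j\rtimes Q$ acts isometrically on $Y_j$
and $W_j$. An element $g$ with image $\bar g\in Q$ acts by
$(x,u)\mapsto(g\cdot x,\bar gu)$.

For $i,j\in J$, choose $x_{ji}\in A$ with $\nu_j(x_{ji})=i$. The values of
$\nu_j$ on a coset of $A^+$ form a residue class modulo $2k$. So the cosets
$x_{ji}A^+$, for $i\in J$, represent the $\Gamma_j$-orbits of cosets of $A^+$
exactly once each. Let $\Gamma_S$ be the kernel of the homomorphism
$A(S)\rtimes Q\to\Z$ sending every face to $1$. The stabilizer of $x_{ji}A^+$ in
$\Gamma_j$ is $x_{ji}\Gamma_S^+x_{ji}^{-1}$, and the stabilizer of $A^-$ in
$\Gamma_i$ is $\Gamma_S^-$.

\begin{defn}
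Let $\Gamma$ be the fundamental group of the following graph of groups. The
vertex set is $J$ and the vertex groups are the $\Gamma_j$. For each ordered pair
$(j,i)$ there is an edge from $j$ to $i$ with group $\Gamma_S$, embedded in
$\Gamma_j$ by $\gamma\mapsto x_{ji}\gamma^+x_{ji}^{-1}$ and in $\Gamma_i$ by
$\gamma\mapsto\gamma^-$.
\end{defn}

The projections $\Gamma_j\to Q$ extend to a homomorphism $\Gamma\to Q$ that is
trivial on the stable letters. Let $H$ be its kernel, so that
$\Gamma=H\rtimes Q$. The stabilizers in $H$ of the vertices of the Bass--Serre
tree $\mathcal{T}$ are conjugates of the $N_j$. Hence $H$ is torsion-free.

We turn to the spaces. If $y\in A(S)$ has exponent sum $n$ then
\begin{equation}\label{eq:step}
\nu_j(x_{ji}y^+)=i-2kn\quad\text{and}\quad
\nu_i(y^-)=f(i)-2m_in=\frac{m_i}{k}(i-2kn).
\end{equation}
So for $u\in\R^{V(S)}$ with $\Sigma u=i-2kn$ we may consider the map
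\begin{equation}\label{eq:port}
(x_{ji}y^+,\,u^+)\longmapsto\Bigl(y^-,\,\frac{m_i}{k}u^-\Bigr).
\end{equation}
It multiplies coordinates and weights by the same factor. It therefore preserves
the norm \eqref{eq:norm} and commutes with the gluings $\tau_v$. By
Theorem~\ref{thm:cat0}, it extends to an isometry from a closed convex subspace
of $W_j$ onto a closed convex subspace of $W_i$. This isometry is
$\Gamma_S$-equivariant. On chain vectors, the same formula identifies a
subcomplex of $Y_j$ with a subcomplex of $Y_i$, isometrically on each cell.

\begin{defn}
Take a copy of $W_j$ for each vertex $g\Gamma_j$ of $\mathcal{T}$, and glue
adjacent copies by the translates of \eqref{eq:port}. Let $W$ be the completion
of the resulting space. Let $Y$ be the complex obtained by gluing copies of the
$Y_j$ in the same way, with its path metric.
\end{defn}

The group $\Gamma$ acts isometrically on both spaces, and we have an equivariant
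$1$-Lipschitz map $I\colon Y\to W$. Applying Theorem~\ref{thm:glue} to finite
subtrees of $\mathcal{T}$ shows that $W$ is $\CAT(0)$. For the moment we allow
distances in $Y$ to be infinite. Connectedness of $Y$ will follow from
Proposition~\ref{prop:R}.

\begin{lem}\label{lem:geometric}
The group $H$ acts freely, properly and cocompactly on $Y$.
\end{lem}

\begin{proof}
By Remark~\ref{rmk:cocompact}, there are finitely many orbits of cells, and each
cell of $Y_j$ has a nonempty set of labels. A cell with labels in $V(S^+)$ is
glued along exactly one edge of $\mathcal{T}$, to a cell with labels in
$V(S^-)$. A cell with labels in $V(S^-)$ is glued along at most $|J|$ edges, and
no other cells are glued. Since $S^-$ and $S^+$ are disjoint, each cell of $Y$
lies in only finitely many vertex spaces. So its stabilizer in $H$ has a finite
index subgroup that preserves one of these vertex spaces, and that subgroup is
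trivial by Remark~\ref{rmk:cocompact}. As $H$ is torsion-free, all cell
stabilizers are trivial. The lemma follows.
\end{proof}

By a \emph{chamber of $W$} we mean a vertex $g\Gamma_j$ of $\mathcal{T}$ together
with a chamber $g\Omega_x$ of its vertex space. Such a chamber $c$ has
\emph{type} $j$ and \emph{scale} $\nu(c)=\nu_j(x)$. We write $(c,u)$ for its
points, and $[c,u]$ for the point of $Y$ given by a chain vector $u$. These
coordinates are defined by choosing $g\in H$, so $H$ preserves them.

The coset $xA^+$ determines a unique edge of $\mathcal{T}$ leaving $g\Gamma_j$.
Along this edge, \eqref{eq:port} glues the part of $c$ supported in $V(S^+)$ to
the part of a chamber $c^+$ supported in $V(S^-)$. We call $c^+$ the
\emph{successor} of $c$. The map $c\mapsto c^+$ is $\Gamma$-equivariant and, by
\eqref{eq:step},
\begin{equation}\label{eq:succ}
c^+\text{ has type }\nu(c)\bmod 2k\quad\text{and}\quad\nu(c^+)=f(\nu(c)).
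\end{equation}
The gluing multiplies coordinates by $\nu(c^+)/\nu(c)$.

\begin{prop}\label{prop:R}
There is an $H$-equivariant Lipschitz map $R\colon W\to Y$ with
$R\circ I=\mathrm{id}_Y$.
\end{prop}

\begin{proof}
Let $c$ be a chamber, and put $c_0=c$ and $c_{e+1}=c_e^+$. Every chain in $V(T)$
lies in some $V(M_e)$. For a chain vector $u$ supported in $V(M_e)$ with
$\Sigma u=\nu(c)$, define
\[
\theta_c(u)=\Bigl[c_e,\ \frac{\nu(c_e)}{\nu(c)}\,\iota^{-e}u\Bigr]\in Y .
\]
If $u$ is supported in both $V(M_e)$ and $V(M_{e+1})$ then the two values agree,
by \eqref{eq:port}. With $r$ as in Proposition~\ref{prop:r}, put
\[
R(c,u)=\theta_c(r(u)).
\]

We check that $R$ respects both kinds of gluing. Suppose first that
$\supp u\subset\St(v)$, and let $c'$ be the chamber glued to $c$ by $\tau_v$. By
Proposition~\ref{prop:r}(3) and \eqref{eq:shift},
\[
R(c',\tau_vu)=[c',\,r(u)-\omega_ve_v]=[c,r(u)]=R(c,u).
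\]
Next let $u\in\R^{V(S)}$ have sum $\nu(c)$, and put $a=\nu(c^+)/\nu(c)>0$. By
parts (4) and (1) of Proposition~\ref{prop:r},
\[
R(c,u^+)=\theta_c\bigl(\iota\,r(u^-)\bigr)
=\theta_{c^+}\bigl(a\,r(u^-)\bigr)=R(c^+,au^-).
\]

We now show that $R$ is uniformly Lipschitz on chambers. Let $F_c$ be the set of
chain vectors of sum $\nu(c)$ supported in $V(M_0\cup\dots\cup M_d)$. It is a
finite union of affine subspaces, one for each chain. Only finitely many norms
\eqref{eq:norm} and finitely many ratios $\nu(c_e)/\nu(c)$ with $e\le d$ occur.
So $\theta_c$ is $C$-Lipschitz on each of these subspaces, with $C$ independent
of $c$. Every point of $F_c$ has a neighborhood covered by the subspaces through
that point, so $\theta_c$ multiplies lengths of paths in $F_c$ by at most $C$.
Since $r$ is Lipschitz and maps segments of $c$ to paths in $F_c$, the claim
follows.

Distances in $W$ are infima of lengths of paths through chambers, and $Y$ is
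complete by Lemma~\ref{lem:geometric}. So $R$ extends to a Lipschitz map on each
vertex space, and then on $W$. It is $H$-equivariant because $H$ preserves
coordinates, scales and successors. Finally, $R\circ I=\mathrm{id}_Y$ by
Proposition~\ref{prop:r}(2).
\end{proof}

\section{Elements of order six and the proof of the main result}
\label{sec:proof}

In this section we classify the finite order elements of $Hq$ up to conjugacy,
and then choose $f$ so as to simulate a counter machine.

Let $c$ be a chamber of $W$. Its stabilizer in $\Gamma$ is a conjugate of
$xQx^{-1}\subset\Gamma_j$ for some $x\in A$ and $j\in J$. So this stabilizer
contains a unique element $q_c$ of $Hq$. The element $q_c$ also stabilizes $c^+$,
and hence $q_c=q_{c^+}$.

\begin{lem}\label{lem:classes}
Every finite order element of $Hq$ is equal to $q_c$ for some chamber $c$. The
elements $q_c$ and $q_{c'}$ are conjugate in $\Gamma$ if and only if $\nu(c)$ and
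$\nu(c')$ lie in the same grand orbit of $f$.
\end{lem}

\begin{proof}
Let $g\in Hq$ have finite order. It fixes a nonempty subtree of $\mathcal{T}$. By
Lemma~\ref{lem:fixed}, it stabilizes exactly one chamber at each vertex of this
subtree. This proves the first statement.

Consider an edge of the subtree. At its initial vertex, $g$ stabilizes the
corresponding coset of $A^+$. By Lemma~\ref{lem:fixed} applied to $S$, the
chamber stabilized by $g$ at that vertex belongs to this coset. So the chamber
stabilized by $g$ at the terminal vertex is its successor. By \eqref{eq:succ} and
connectedness of the subtree, the scales of all chambers stabilized by $g$ lie in
one grand orbit. Since $\Gamma$ preserves scales, this grand orbit depends only
on the conjugacy class of $g$.

Conversely, chambers of the same type and scale lie in the same $\Gamma$-orbit.
If $\nu(c)=\nu(c')$ then, by \eqref{eq:succ}, this applies to the successors of
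$c$ and $c'$. So the conjugacy class of $q_c$ depends only on $\nu(c)$. As
$q_c=q_{c^+}$, the classes attached to $n$ and $f(n)$ coincide.
\end{proof}

We can now prove Theorem~\ref{realize}, whose statement we repeat.

\realize*

\begin{proof}
Parts (1) and (2) are Lemma~\ref{lem:geometric} and Proposition~\ref{prop:R}, and
$\dim Y=4$ by Remark~\ref{rmk:cocompact}. Since $Y$ is a retract of $W$, it is
contractible. In particular, $\Gamma$ is finitely presented. The bijection in (3)
is given by Lemma~\ref{lem:classes}.

It remains to compute representatives. Fix a face $v$ of $M$ lying in neither
$S^-$ nor $S^+$. For odd $n$, put $\ell=(f(1)-n)/2$. Then $\nu_1(v^\ell)=n$, so
\[
g_n=v^\ell qv^{-\ell}\in\Gamma_1
\]
represents the class corresponding to $n$. Each $\Gamma_j$ is a subgroup with
decidable membership in $A\rtimes Q$, which has decidable word problem, and the
edge embeddings are computable. So $\Gamma$ has a recursively enumerable
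presentation whose generators are the stable letters and all elements of the
$\Gamma_j$. Enumerating the consequences of its relations, we eventually find an
expression for $g_n$ in any fixed finite generating set.
\end{proof}

\begin{lem}\label{lem:minsky}
There is a Conway function with a grand orbit that is not recursive.
\end{lem}

\begin{proof}
We use Conway's encoding \cite{Con72}. A two-counter machine has finitely many
states, one of which is the halting state $h$. At any other state it either
increments a specified counter, or it decrements a specified counter if that
counter is positive. It then moves to a specified state, which in the second case
may depend on whether the counter was zero. By Minsky
\cite[Chapter~14]{Min67}, there is such a machine for which the set of
configurations that lead to $h$ is not recursive. We may assume that it empties
both counters before entering $h$.

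Choose a prime $p_s>5$ for each state $s$, all distinct, and let
$k=15\prod_sp_s$. Encode the configuration with state $s$ and counter values
$n_1,n_2$ as $p_s3^{n_1}5^{n_2}$. Suppose that an odd integer $n$ is divisible by
exactly one $p_s$, and that $s\ne h$. If $s$ increments the first counter and
moves to $s'$, put $f(n)=3p_{s'}n/p_s$. If $s$ decrements the first counter and
moves to $s'$, or else moves to $s''$, put $f(n)=p_{s'}n/(3p_s)$ when $3$ divides
$n$, and $f(n)=p_{s''}n/p_s$ otherwise. Treat the second counter in the same way,
with $5$ in place of $3$. For all other odd $n$, put $f(n)=n$.

The ratio $f(n)/n$ depends only on $n$ modulo $k$, and $k$ times this ratio is a
positive odd integer. Also $f(n)$ is always an integer. So $f$ is a Conway
function. Since $f(p_h)=p_h$, the code of a configuration with state $s\neq h$
lies in the grand orbit of $p_h$ exactly when the configuration leads to $h$.
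\end{proof}

It remains to prove the main theorem.

\main*

\begin{proof}
Apply Theorem~\ref{realize} to the function $f$ of Lemma~\ref{lem:minsky}, and
let
\[
G=\{(\gamma,n)\in\Gamma\times\Z : \gamma\in Hq^n\}.
\]
This group is an extension of $\Z$ with kernel $H$, and it contains
$G_0=H\times6\Z$ with index six. It acts freely, properly and cocompactly on the
contractible complex $Y'=Y\times\R$. This proves (1).

The projection $G\to\Gamma$ is onto and the factor $\Z$ is central. So $(g_n,1)$
and $(g_{n'},1)$ are conjugate in $G$ if and only if $g_n$ and $g_{n'}$ are
conjugate in $\Gamma$. A word for $(g_n,1)$ can be computed by lifting a word for
$g_n$ and multiplying by a suitable power of $(1,6)$. Thus a solution of the
conjugacy problem for $G$ would decide membership in each grand orbit of $f$.
This proves (3).

Finally, let $W'=W\times\R$, and extend $I$ and $R$ by the identity on $\R$. For
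$a,b\in W'$, let $\gamma_{a,b}$ be the unit speed geodesic from $a$ to $b$,
extended so as to stay at $b$. Convexity of the $\CAT(0)$ metric gives
\begin{equation}\label{eq:convex}
d\bigl(\gamma_{a,b}(t),\gamma_{a',b'}(t)\bigr)\le 2\,d(a,a')+2\,d(b,b').
\end{equation}
Let $\alpha\colon G\to W'$ be an orbit map $G\to Y'$ followed by $I$. Let
$\beta\colon W'\to G$ be $R$ followed by a quasi-inverse of that orbit map. Both
maps are Lipschitz up to an additive constant, and $\beta\circ\alpha$ is at
bounded distance from the identity. For $g\in G$, put $\sigma_g(0)=1$ and, for
integers $t>0$, put
\[
\sigma_g(t)=
\begin{cases}
\beta\bigl(\gamma_{\alpha(1),\alpha(g)}(t)\bigr)
  & \text{if } t<d(\alpha(1),\alpha(g)),\\
g & \text{otherwise.}
\end{cases}
\]
For every $t$, the element $\sigma_g(t)$ is uniformly close to
$\beta(\gamma_{\alpha(1),\alpha(g)}(t))$. By \eqref{eq:convex}, the $\sigma_g$
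form a linearly bounded combing, which proves (2).

If we carry out the same construction for $G_0$ then $\alpha$ is equivariant.
Since $G_0$ acts freely on $Y'$ and commutes with $R$, we can choose $\beta$ to
be equivariant as well. Then $g'\sigma_g(t)$ is uniformly close to
$\beta(\gamma_{\alpha(g'),\alpha(g'g)}(t))$, and \eqref{eq:convex} shows that the
combing of $G_0$ is a bicombing.
\end{proof}

\end{document}
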